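\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hC}{\widehat{\mathcal{C}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sy}{\mathsf{y}}

\begin{document}

\title{No exceptional words on quasi-transitive graphs}
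\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{percolation of words}, one tries to read infinite binary sequences along self-avoiding paths of a Bernoulli site percolation configuration. Nolin, Tassion and Teixeira proved that on $\ZZ^d$, $d\ge3$, almost surely all words can be read when $p_c<p<1-p_c$. We prove the same on every infinite quasi-transitive graph. This is the quasi-transitive case of a conjecture of de Lima and Sidoravicius, which we show to be false for general graphs of bounded degree.

On $\ZZ^d$, $d\ge3$, and in the same range of $p$, we also prove that all words are seen from the neighbors of a single vertex. At $p=\frac12$ this was known for $d\ge40$. Finally, when the growth is at least cubic, we show that the probability of missing some word from a finite set has the same exponential rate as the probability of missing the less likely constant word.
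\end{abstract}

\section{Introduction}

\subsection*{Percolation of words}

Let $G=(V,E)$ be an infinite, connected, locally finite graph. Give each vertex $v$ an independent color $\omega_v$, equal to $1$ with probability $p$ and to $0$ otherwise. We write $\PP_p$ for the law of $\omega$, and $p_c=p_c^{\mathrm{site}}(G)$ for the threshold above which the $1$'s form an infinite cluster. If $p_c<p<1-p_c$, both colors percolate, so both constant sequences can be read along infinite self-avoiding paths. Benjamini and Kesten \cite{BK} asked which other sequences can be read, and called this problem \emph{percolation of words}.

By a coupling of Wierman \cite{Wierman,Lima}, no fixed sequence is harder to read than the less likely constant one. However, there are uncountably many sequences, and reading one of them is in general not a monotone event. The coupling therefore leaves room for \emph{exceptional} words, which are chosen after looking at $\omega$ and cannot be read anywhere. Nolin, Tassion and Teixeira \cite{NTT} proved that there are none on $\ZZ^d$, $d\ge3$, for $p_c<p<1-p_c$. De Lima and Sidoravicius had conjectured this for every graph of bounded degree (part II.c of the classification conjecture in \cite[Section~1.2]{HLNS}, where the two endpoints are interchanged in print).

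\subsection*{Main results: no exceptional words}

Let $\Xi:=\{0,1\}^{\NN}$, with $\NN=\{0,1,\ldots\}$. A word $\xi\in\Xi$ is \emph{seen from} $v$ if there is a self-avoiding path $v=v_0\sim v_1\sim\cdots$ with $\omega_{v_i}=\xi_i$ for all $i\ge0$. Let $S(v)$ be the set of these words, and put $S_A:=\bigcup_{v\in A}S(v)$ and $S_\infty:=S_V$. A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits on $V$.

\begin{theorem}\label{thm:main}
Let $G$ be an infinite, connected, locally finite, quasi-transitive graph. For every $p\in(p_c,1-p_c)$,
\[
\PP_p(S_\infty=\Xi)=1.
\]
\end{theorem}

The interval is optimal up to its endpoints, since one of the constant words is not seen when $p\notin[p_c,1-p_c]$. The theorem covers all Cayley graphs, and also all two-dimensional periodic graphs. In particular, it applies to a slab $\ZZ^2\times\{0,\ldots,l\}^{d-2}$ as soon as both colors percolate there, whereas \cite{NTT} requires $l$ to be large. We prove a quantitative version, Theorem~\ref{thm:strong}, which on $\ZZ^d$ identifies the exponential rate in the surface-order estimate of \cite{NTT}.

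Our second result answers a question left open in the last section of \cite{NTT}: on $\ZZ^3$ at $p=\frac12$, are all words seen from the neighbors of one vertex?

\begin{theorem}\label{thm:single}
Let $G=\ZZ^d$, $d\ge3$, and $p\in(p_c,1-p_c)$. Then
\[
\PP_p\big(S(0)=\{\xi\in\Xi:\xi_0=\omega_0\}\big)>0.
\]
Consequently, almost surely there is a vertex $v$ with $\bigcup_{v'\sim v}S(v')=\Xi$.
\end{theorem}

Finally, the symmetry assumption in Theorem~\ref{thm:main} cannot be dropped. The conjecture is false in the generality in which it was stated.

\begin{theorem}\label{thm:counter}
For every $\ve>0$, there is an infinite connected graph of bounded degree with $p_c\le\ve$, on which $S_\infty\ne\Xi$ for every coloring $\omega$.
\end{theorem}

As in \cite{NTT}, the task is to beat the number $2^n$ of words of length $n$. If $G$ has at least cubic growth, we explore each word breadth-first. The exploration is unlikely to become thin after $n$ steps, because it could then be stopped at little cost, and this would create a large finite cluster. Supercritical sharpness gives a bound $e^{-cn^{4/3}}$, which is enough. If $G$ has quadratic growth, this argument only gives $e^{-cn}$ with $c$ small. There we show that every word can be read at several speeds, so that the positions available at a given time fill a two-dimensional region. A stretch of the word can spoil only a small part of that region.

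\subsection*{Previous results}

At $p=\frac12$, Benjamini and Kesten \cite{BK} proved that all words are seen on $\ZZ^d$ for $d\ge10$, and that they are seen from the neighbors of one vertex for $d\ge40$. They also constructed a tree on which every fixed word is almost surely seen, although not all words are. Kesten, Sidoravicius and Zhang proved that all words are seen, even from the neighbors of one vertex, on the close-packed square lattice for $p_c<p<1-p_c$ \cite{KSZ2}, and that almost all words are seen on the critical triangular lattice \cite{KSZ1}. On $\ZZ^d$, $d\ge3$, words with long runs were treated in \cite{HLNS} before the general result of \cite{NTT}. More recent work concerns long-range models; see \cite{GLS,CG}.

Our main input is the proof of supercritical sharpness by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. Their theorem concerns bond percolation on transitive graphs. We need it for site percolation and in domains without symmetry, so we rerun their argument in Section~\ref{sec:sharp}; the ideas of that section are theirs. On $\ZZ^d$, the corresponding tail bound for finite clusters goes back to Kesten and Zhang \cite{KZ}. The principle that such bounds force the infinite cluster to expand is familiar from anchored isoperimetry \cite{Hutchcroft,DLRSV}.

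\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects notation and tools. In Section~\ref{sec:main} we state Theorem~\ref{thm:strong}, prove it for graphs of at least cubic growth, and deduce Theorem~\ref{thm:single}. Section~\ref{sec:quad} treats quadratic growth by renormalization. Two inputs on ordinary percolation are proved afterwards: supercritical sharpness (Section~\ref{sec:sharp}) and a connection estimate in rectangles (Section~\ref{sec:rect}). Section~\ref{sec:counter} proves Theorem~\ref{thm:counter}, and Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $B_r(x)$ for the ball in the graph distance, and $\partial W$ for the set of vertices outside $W$ with a neighbor in $W$. Vertices of color $1$ are called \emph{open}, and a path is open if all its vertices are. The events $A\conn T$ and $A\conn\infty$ refer to open paths. Let $\cC_A$ be the union of the open clusters meeting $A$, and let
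\[
\hC_A:=A\cup\cC_A\cup\partial\cC_A
\]
be the set of vertices inspected when exploring $\cC_A$. The event $\{\hC_A=W\}$ depends only on the colors in $W$.

Let $\kappa(W,T)$ be the smallest size of a set of vertices meeting every path from $W$ to $T$. By Menger's theorem, in a finite graph this is also the largest number of disjoint such paths. For finite $W$, we define $\kappa(W)$ as the smallest size of a set meeting every infinite self-avoiding path started in $W$. Closing such a set gives
\begin{equation}\label{eq:lower}
\PP_p(A\nconn\infty)\ge(1-p)^{\kappa(A)}.
\end{equation}

Put $\Xi_n:=\{0,1\}^n$ and $\xi^{(s)}:=(\xi_s,\xi_{s+1},\ldots)$. If $A$ is finite, K\"onig's lemma shows that $\xi\in S_A$ as soon as every prefix of $\xi$ is read along a self-avoiding path started in $A$. In particular, $\{S_A=\Xi\}$ is measurable; for $\{S_\infty=\Xi\}$, see \cite[Proposition~2]{BK}. Throughout,
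\[
\bar p:=\min(p,1-p).
\]
The letters $c,C$ denote positive constants that may depend on the graph and on the percolation parameters, and may change from line to line.

\subsection{Geometric properties}\label{sec:geometry}

Let $G$ be infinite and quasi-transitive. By the theorems of Gromov and Trofimov \cite[Theorem~5.11]{Woess}, the volume $|B_r(o)|$ is either of order $r^d$ for an integer $d\ge1$, or eventually larger than any polynomial. If the growth is linear, infinitely many spheres have bounded size, so $p_c=1$ and there is nothing to prove. Two cases remain.

\paragraph{At least cubic growth.} If $|B_r(o)|\ge cr^3$, then $|\partial W|\ge c|W|^{2/3}$ for every finite $W$. For transitive graphs this is the inequality of Coulhon and Saloff-Coste \cite{CSC}, in the form of \cite[Lemma~7.2]{LMS}. It extends to $G$, which is roughly isometric to a transitive graph. It implies
\begin{equation}\label{eq:I}\tag{I}
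\kappa(W)\ge c|W|^{2/3}\quad\text{for every finite }W.
\end{equation}
Indeed, if $\Pi$ separates $W$ from infinity, the components of $G\setminus\Pi$ meeting $W$ form a finite set of at least $|W|-|\Pi|$ vertices, whose boundary lies in $\Pi$.

\paragraph{Quadratic growth.} Seifter and Trofimov \cite{ST} proved that a quasi-transitive graph of quadratic growth has a group of automorphisms $\Gamma\cong\ZZ^2$ with finitely many orbits. The action is free, since otherwise $G$ would be roughly isometric to a proper quotient of $\ZZ^2$ and would grow at most linearly.

Choose a connected fundamental domain $F$, that is, a maximal connected set with at most one vertex in each orbit. The elements $g$ such that $gF$ is adjacent to $F$ generate $\Gamma$, so two of them are linearly independent. Take these two as the basis of a new group $\Gamma$, and enlarge $F$ to a connected fundamental domain for it. We may then write $V=\ZZ^2\times F$, where:
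\begin{itemize}
\item translations of $\ZZ^2$ are automorphisms, and every \emph{cell} $\{z\}\times F$ is connected;
\item the cells of two nearest neighbors of $\ZZ^2$ are joined by an edge;
\item edges only join cells at $\ell^\infty$-distance at most some constant $\rho\ge1$.
\end{itemize}
We identify a subset of $\ZZ^2$ with the union of its cells. Rows, columns and rectangles are then connected subgraphs of $G$. A finite set $W$ meets at least $(|W|/|F|)^{1/2}$ rows or at least that many columns, so
\begin{equation}\label{eq:I2}
\kappa(W)\ge(|W|/|F|)^{1/2}.
\end{equation}

\subsection{Wierman's coupling}\label{sec:wierman}

We use a breadth-first form of the coupling. Let $(U_v)_{v\in V}$ be i.i.d.\ uniform on $[0,1]$, and set $\omega_v=1$ if and only if $U_v\le p$. Say that $v$ \emph{accepts} the letter $1$ if $U_v\le\bar p$, and the letter $0$ if $U_v>1-\bar p$. Each letter is accepted with probability $\bar p$, and a vertex accepting $i$ has color $i$.

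The \emph{exploration of $\xi$ from a finite set $A$} is defined by $X_0:=A$ and
\[
O_n:=\{v\in X_n: v\text{ accepts }\xi_n\},\qquad X_{n+1}:=\partial O_n\setminus(X_0\cup\cdots\cup X_n).
\]
We also run it inside induced subgraphs.

\begin{lemma}\label{lem:wierman}
Every vertex of $O_n$ is the endpoint of a self-avoiding path that starts in $A$ and reads $\xi_0,\ldots,\xi_n$. The law of $(X_n,O_n)_{n\ge0}$ does not depend on $\xi$: it is that of the breadth-first exploration of $\cC_A$ under $\PP_{\bar p}$, for which $\bigcup_nO_n=\cC_A$ and $\bigcup_nX_n=\hC_A$.
\end{lemma}

\begin{proof}
The sets $O_n$ are disjoint, and each vertex of $O_{n+1}$ has a neighbor in $O_n$. This gives the first claim. No vertex is tested twice, so given the past, the vertices of $X_n$ enter $O_n$ independently with probability $\bar p$. This gives the second.
\end{proof}

\subsection{Supercritical sharpness}

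The following is a version of \cite[Theorem~2]{DERST} for site percolation in finite volume. It is proved in Section~\ref{sec:sharp}.

\begin{proposition}\label{prop:sharp}
Let $\Delta\ge2$ and $0<q<p<1$. There is $\delta=\delta(\Delta,q,p)\in(0,\frac12)$, and for every $r\ge1$ there are $c,C>0$, such that the following holds. Let $H$ be a finite graph with degrees at most $\Delta$, and let $T$ be a set of vertices that are declared to be always open. Assume that
\begin{equation}\label{eq:hyp}
\PP_q(B_r(x)\conn T)\ge1-\delta\quad\text{for every vertex $x$ of $H$.}
\end{equation}
Then, for every set of vertices $A$ and every $n\ge0$,
\[
\PP_p\big(A\nconn T,\ \kappa(\hC_A,T)\ge n\big)\le Ce^{-cn}.
\]
\end{proposition}

On an infinite graph, the natural assumption is
\begin{equation}\label{eq:U}\tag{U}
\lim_{r\to\infty}\ \inf_{x\in V}\PP_q(B_r(x)\conn\infty)=1\quad\text{for every }q>p_c.
\end{equation}
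Quasi-transitive graphs satisfy \eqref{eq:U}, by the zero-one law.

\begin{corollary}\label{cor:sharp}
Let $G$ have bounded degree and satisfy \eqref{eq:U}, and let $p\in(p_c,1)$. For every finite $A$ and every $n\ge0$,
\[
\PP_p\big(A\nconn\infty,\ \kappa(\hC_A)\ge n\big)\le Ce^{-cn}.
\]
In particular, $\PP_p(A\nconn\infty)\le Ce^{-c\kappa(A)}$.
\end{corollary}

\begin{proof}
Fix $q\in(p_c,p)$, and choose $r$ such that the infimum in \eqref{eq:U} is at least $1-\delta$. Let $\Lambda$ be a large ball, $T=\partial\Lambda$, and $H$ the graph induced on $\Lambda\cup T$. A ball of $H$ either meets $T$ or is a ball of $G$, so \eqref{eq:hyp} holds. If $\hC_A\subseteq\Lambda$, then $A\nconn T$ and $\kappa(\hC_A,T)\ge\kappa(\hC_A)$. Apply Proposition~\ref{prop:sharp} and let $\Lambda\uparrow V$.
\end{proof}

\section{Main result}\label{sec:main}

\subsection{Statement}

\begin{theorem}\label{thm:strong}
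Let $G$ be as in Theorem~\ref{thm:main}, let $o\in V$, and let $p\in(p_c,1-p_c)$.
\begin{itemize}
\item[1.] There are $c,C>0$ such that for all $m\ge1$,
\begin{equation}\label{eq:strong1}
\PP_p\big(S_{B_m(o)}\ne\Xi\big)\le Ce^{-c\kappa(B_m(o))}.
\end{equation}
\item[2.] If $G$ has at least cubic growth, there is $C>0$ such that for every finite non-empty set $A$,
\begin{equation}\label{eq:strong2}
\PP_{\bar p}(A\nconn\infty)\le\PP_p(S_A\ne\Xi)\le e^{C\kappa(A)^{3/4}}\,\PP_{\bar p}(A\nconn\infty).
\end{equation}
\end{itemize}
\end{theorem}

Theorem~\ref{thm:main} follows from \eqref{eq:strong1}, since $\kappa(B_m(o))\to\infty$ by \eqref{eq:I} or \eqref{eq:I2}. By \eqref{eq:lower}, the order of the exponent in \eqref{eq:strong1} is optimal. By Corollary~\ref{cor:sharp}, $-\log\PP_{\bar p}(A\nconn\infty)$ is of order $\kappa(A)$, so \eqref{eq:strong2} gives
\[
\frac{\log\PP_p(S_A\ne\Xi)}{\log\PP_{\bar p}(A\nconn\infty)}\longrightarrow1\qquad\text{as }|A|\to\infty.
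\]
For boxes in $\ZZ^d$, the result of \cite{NTT} is that this ratio stays bounded away from $0$.

\subsection{Proof of Theorem~\ref{thm:strong}}

We begin with an inequality that holds on every locally finite graph.

\begin{lemma}\label{lem:union}
For every $p\in(0,1)$ and every finite non-empty set $A$,
\[
\PP_p(S_A\ne\Xi)\le\sum_{n\ge1}4^n\,\PP_{\bar p}\big(n^2/2\le|\hC_A|<\infty\big).
\]
\end{lemma}

\begin{proof}
Explore $\xi$ from $A$, and let $E_n(\xi)$ be the event that $n$ is the first index with $|X_n|\le n$. If $\xi\notin S_A$, then some $X_n$ is empty, so $E_n(\xi)$ occurs for some $n\ge1$. The event $E_n(\xi)$ depends on $\xi$ only through $\xi_0,\ldots,\xi_{n-1}$, so there are at most $2^n$ such events for each $n$.

On $E_n(\xi)$ we have $|X_0|+\cdots+|X_{n-1}|\ge1+\cdots+n\ge n^2/2$. Given $E_n(\xi)$, the set $O_n$ is empty with probability at least $(1-\bar p)^n\ge2^{-n}$, and then the exploration stops. By Lemma~\ref{lem:wierman},
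\[
2^{-n}\,\PP(E_n(\xi))\le\PP_{\bar p}\big(n^2/2\le|\hC_A|<\infty\big).
\]
A union bound concludes the proof.
\end{proof}

\begin{proposition}\label{prop:cubic}
Let $G$ be an infinite connected graph of bounded degree satisfying \eqref{eq:U} and \eqref{eq:I}, and let $p\in(p_c,1-p_c)$. Then \eqref{eq:strong2} holds for every finite non-empty set $A$, and $\PP_p(S_A\ne\Xi)\le Ce^{-c\kappa(A)}$.
\end{proposition}

\begin{proof}
Write $k:=\kappa(A)$ and $\pi:=\PP_{\bar p}(A\nconn\infty)$. Then $\pi$ is the probability that the less likely constant word is not seen from $A$, which gives the lower bound in \eqref{eq:strong2}. Also, $\pi\ge2^{-k}$ by \eqref{eq:lower}.

By \eqref{eq:I} and Corollary~\ref{cor:sharp}, the $n$-th term in Lemma~\ref{lem:union} is at most
\[
4^n\min\big(\pi,\ Ce^{-cn^{4/3}}\big).
\]
Let $n_0:=\lceil C_0k^{3/4}\rceil$, where the constant $C_0$ is so large that $4^nCe^{-cn^{4/3}}\le2^{-n-k}$ for all $n\ge n_0$. The terms with $n<n_0$ sum to at most $4^{n_0}\pi$, and the others to at most $2^{-k}\le\pi$. This proves \eqref{eq:strong2}. The last claim follows because $\pi\le Ce^{-ck}$.
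\end{proof}

This proves both parts of Theorem~\ref{thm:strong} when the growth is at least cubic. When it is quadratic, $\kappa(B_m(o))\le Cm$, so the proof is completed by the next proposition, established in Section~\ref{sec:quad}.

\begin{proposition}\label{prop:quad}
Let $G$ be quasi-transitive with quadratic growth, and let $p\in(p_c,1-p_c)$. Then $\PP_p(S_{B_m(o)}\ne\Xi)\le Ce^{-cm}$ for all $m\ge1$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:single}}

We color a neighborhood of the origin by hand, so that every word reaches all the points of a long segment. Only a few different segments are needed, and Proposition~\ref{prop:cubic} continues the word from there.

\paragraph{A half-space.} Let $\HH:=\{x\in\ZZ^d:x_1+\cdots+x_d\ge0\}$. Grimmett and Marstrand \cite[Theorem~A]{GM} proved the following for site percolation: if $P\subseteq\ZZ^d$ is connected with $p_c(P)<1$, then $p_c(2kP+[-k,k]^d)$ comes arbitrarily close to $p_c(\ZZ^d)$ for suitable $k$. Taking $P=\NN^d$ gives $p_c(\HH)=p_c(\ZZ^d)$. Since $x+\HH\subseteq\HH$ for $x\in\HH$, the graph $\HH$ satisfies \eqref{eq:U}.

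Let $W\subseteq\HH$ be finite, and let $\pi_i$ be the projection along the $i$-th basis vector $e_i$. Rays in direction $e_i$ stay in $\HH$, so the Loomis--Whitney inequality gives
\begin{equation}\label{eq:LW}
\kappa(W)\ge\max_i|\pi_i(W)|\ge|W|^{(d-1)/d}.
\end{equation}
Thus \eqref{eq:I} holds, and Proposition~\ref{prop:cubic} applies to $\HH$.

Identify $\ZZ^3$ with $\ZZ^3\times\{0\}^{d-3}$. For $R\ge1$ and $0\le j\le R/2$, put
\[
\HH_R:=\{x:x_1+\cdots+x_d\ge R+1\},\qquad Y_j:=\{(a,b,j+1):a,b\in\NN,\ a+b=R-j\}.
\]
The graph $\HH_R$ is a translate of $\HH$ containing $Y_j$, and $\kappa(Y_j)\ge R/2$ in $\HH_R$ by \eqref{eq:LW}. Let $\mathcal E_1$ be the event that, for every $j\le R/2$, all words are seen from $Y_j$ inside $\HH_R$ and from $-Y_j$ inside $-\HH_R$. Then $\PP_p(\mathcal E_1)\ge1-CRe^{-cR}$. Fix $R$ such that this is positive.

\paragraph{The coloring near the origin.} Let $\mathcal E_2$ be the event that for all $(a,b,h)\in\NN^3$ with $1\le a+b+h\le R$,
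\[
\omega_{(a,b,h)}\equiv h\pmod2\qquad\text{and}\qquad\omega_{-(a,b,h)}\equiv a+b\pmod2.
\]
It has positive probability, and $\mathcal E_1$, $\mathcal E_2$ and $\omega_0$ are independent. Assume that $\mathcal E_1\cap\mathcal E_2$ occurs, and let $\xi$ be a word with $\xi_0=\omega_0$. Call $i\in\{1,\ldots,R\}$ a \emph{change} if the $i$-th term of $(0,\xi_1,\ldots,\xi_R)$, indexed from $0$, differs from the previous one. Let $s$ be the number of changes.

If $s\le R/2$, walk from $0$ with a step $e_3$ at each change, and a freely chosen step $e_1$ or $e_2$ at the other times. Every such walk is self-avoiding and reads $\xi_0,\ldots,\xi_R$. Their endpoints cover $Y_s-e_3$.

If $s>R/2$, use a freely chosen step $-e_1$ or $-e_2$ at each change, and the step $-e_3$ at the other times. These walks also read $\xi_0,\ldots,\xi_R$, and their endpoints cover $-Y_{R-s}+e_3$.

In both cases, $\mathcal E_1$ provides a continuation reading $\xi^{(R+1)}$ in a half-space that the walk has not visited. Hence $\xi\in S(0)$, which proves the first claim. The second follows by ergodicity and by deleting the first letter. \qed

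\section{Proof of Proposition~\ref{prop:quad}}\label{sec:quad}

We use the coordinates $V=\ZZ^2\times F$ of Section~\ref{sec:geometry}. Let $L$ be a large integer, and set
\[
\ell:=\lfloor\sqrt L\rfloor,\qquad N:=L^6.
\]
Constants do not depend on $L$ until $L$ is fixed in Section~\ref{sec:conclusion}. We need one estimate on ordinary percolation, proved in Section~\ref{sec:rect}.

\begin{proposition}\label{prop:rect}
Let $p\in(p_c,1)$. There are $\theta,c,C>0$ such that the following holds for all large $L$. Let $D$ be a rectangle of width $L$ and height between $L$ and $L^5$. Let $Q$ be a square of side $\ell$ attached to the right side of $D$, whose rows are among those of $D$. For $x\in D$, let $\cC_x^D$ be the open cluster of $x$ in $D$. Then
\begin{align}
\PP_p\big(\cC_x^D\text{ is adjacent to }Q\big)&\ge\theta,\label{eq:rect1}\\
\PP_p\big(|\cC_x^D|\ge\ell,\ \cC_x^D\text{ is not adjacent to }Q\big)&\le Ce^{-c\sqrt\ell}.\label{eq:rect2}
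\end{align}
\end{proposition}

We apply it at the parameter $\bar p$.

\subsection{Renormalization setting}

Words will be read through vertical strips from left to right, which keeps the paths self-avoiding.

\begin{description}
\item[Boxes:] For $j,k,k'\in\ZZ$ with $|k-k'|\le4$, let $I_j:=[jL,(j+1)L)$. Define the strip $\Sigma_j:=I_j\times\ZZ$, and the box and corridor
\[
B^{j,k}:=I_j\times[kL^4,kL^4+L),\qquad D^{j,k,k'}:=I_j\times\big[\min(k,k')L^4-L,\ \max(k,k')L^4+2L\big).
\]

\item[Seeds:] A vertex $x\in\Sigma_j$ is a \emph{$w$-seed} if the exploration of the word $w$ from $x$ inside $\Sigma_j$ has $O_\ell\ne\emptyset$. This depends only on $w_0,\ldots,w_\ell$ and on the variables $U_v$ for $v\in\Sigma_j$ within distance $\rho\ell$ of $x$. It has probability at least $\theta$, by Lemma~\ref{lem:wierman} and \eqref{eq:rect1} applied with a square $Q$ at distance at least $L/4$ from $x$.

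\item[Good steps:] Let $w\in\Xi_{3N}$. The \emph{step} $(j,k,k')$ is \emph{$w$-good} if the following holds for every $s<2N$ and every $w^{(s)}$-seed $x\in B^{j,k}$. There are $s'>s$ and a self-avoiding path in $D^{j,k,k'}$ that starts at $x$, reads $w_s,\ldots,w_{s'-1}$, and ends at a neighbor of a $w^{(s')}$-seed in $B^{j+1,k'}$.
\end{description}

The duration $s'-s$ is at most the volume of the corridor, and each edge changes the height by at most $\rho$. Therefore
\begin{equation}\label{eq:duration}
s'-s\le3|F|L^2\quad\text{if }k=k',\qquad\qquad\frac{L^4}{2\rho}\le s'-s\le5|F|L^5\quad\text{if }k\ne k'.
\end{equation}
In particular $s'+\ell<3N$, so the definition makes sense. Since it covers \emph{all} seeds and starting times, goodness does not depend on how the box was reached.

\begin{lemma}\label{lem:step}
For $L$ large and every $w\in\Xi_{3N}$, a given step is $w$-good with probability at least $1-e^{-cL^{1/4}}$. With at least the same probability, a given box contains a $w$-seed.
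\end{lemma}

\begin{proof}
Along the left side of $B^{j+1,k'}$, place at least $c\ell$ squares $Q_i$ of side $\ell$, at mutual distances larger than $2\rho\ell$. Fix $x\in B^{j,k}$ and $s<2N$, and explore $w^{(s)}$ from $x$ in $D^{j,k,k'}$. Up to step $\ell$, this agrees with the exploration in $\Sigma_j$. So if $x$ is a $w^{(s)}$-seed, then $|\bigcup_nO_n|\ge\ell$. By Lemma~\ref{lem:wierman} and \eqref{eq:rect2}, the probability that $x$ is a $w^{(s)}$-seed while $\bigcup_nO_n$ fails to be adjacent to some $Q_i$ is at most $CLe^{-c\sqrt\ell}$.

Suppose that $\bigcup_nO_n$ is adjacent to every $Q_i$. For each $i$, choose $y_i\in Q_i$ and $n_i$ such that $y_i$ has a neighbor in $O_{n_i}$, using only the variables in $\Sigma_j$. Given those variables, the events that $y_i$ is a $w^{(s+n_i+1)}$-seed are independent, and each has probability at least $\theta$. They all fail with probability at most $(1-\theta)^{c\ell}$.

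A union bound over the $2N|F|L^2$ pairs $(x,s)$ proves the first claim. For the second, test $c\ell$ vertices of the box at mutual distances larger than $2\rho\ell$.
\end{proof}

\subsection{Moving on schedule}

We call $\sz=(\sz_1,\sz_2)\in\ZZ^2$ a \emph{station}, and associate with it the box $B^{L^3\sz_1,\sz_2}$. The station is \emph{$w$-good} if its box contains a $w$-seed and all steps $(j,k,k')$ with
\[
L^3\sz_1\le j<L^3(\sz_1+3),\qquad|k-\sz_2|\le2,\qquad|k'-\sz_2|\le2
\]
are $w$-good. Otherwise it is \emph{$w$-bad}. By Lemma~\ref{lem:step}, a station is $w$-bad with probability at most $\ve_L:=e^{-cL^{1/4}}$. Stations at $\ell^\infty$-distance at least $5$ depend on disjoint sets of variables $U_v$.

Fix $\xi\in\Xi$ and a finite set $A$. Say that $B^{j,k}$ is \emph{reached at time $s$} if there is a self-avoiding path $v_0,\ldots,v_s$ with $v_0\in A$ such that:
\begin{itemize}
\item $v_0,\ldots,v_{s-1}$ lie to the left of $\Sigma_j$ and read $\xi_0,\ldots,\xi_{s-1}$;
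\item $v_s$ is a $\xi^{(s)}$-seed in $B^{j,k}$.
\end{itemize}
A station is \emph{reached in period $t$} if its box is reached at some time in $[tN,(t+1)N)$. Write $w^t:=(\xi_{tN},\ldots,\xi_{(t+3)N-1})\in\Xi_{3N}$.

\begin{lemma}\label{lem:schedule}
Let $L$ be large. If $\sz$ is reached in period $t$ and is $w^t$-good, then $\sz+\su$ is reached in period $t+1$ for every $\su\in\{1,2,3\}\times\{-2,\ldots,2\}$.
\end{lemma}

\begin{proof}
Suppose that $B^{j,k}$ is reached at a time in $[tN,(t+2)N)$ and that the step $(j,k,k')$ is $w^t$-good. Appending the path given by this step, which lies in $\Sigma_j$, shows that $B^{j+1,k'}$ is reached after a duration satisfying \eqref{eq:duration}.

We make $L^3\su_1$ such steps. As long as the time is less than $(t+1)N$, we alternate between the heights $k=\sz_2$ and $k=\sz_2+1$. By \eqref{eq:duration}, this takes at most $2\rho L^2+1<L^3$ steps, and ends at a time in $[(t+1)N,(t+1)N+5|F|L^5)$. We then make one step to the height $\sz_2+\su_2$, and stay at this height for the remaining steps. The final time is at least $(t+1)N$ and at most
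\[
(t+1)N+10|F|L^5+3L^3\cdot3|F|L^2<(t+2)N.\qedhere
\]
\end{proof}

Let $\mathsf W(\sy):=\sy+\{0,\ldots,N-1\}^2$, a window of $N^2$ stations. The next lemma is deterministic and handles all words at once.

\begin{lemma}\label{lem:window}
Let $(\sy_t)_{t\ge0}$ satisfy $\sy_{t+1}-\sy_t\in\{(2,1),(2,-1)\}$. Assume that for all $t\ge0$ and all $w\in\Xi_{3N}$, the window $\mathsf W(\sy_t)$ contains at most $N/4$ stations that are $w$-bad. Then $S_A=\Xi$, where $A$ is the union of the boxes of the stations in $\mathsf W(\sy_0)$.
\end{lemma}

\begin{proof}
Fix $\xi$. We show by induction that at least $N^2/2$ stations of $\mathsf W(\sy_t)$ are reached in period $t$. Then every prefix of $\xi$ is read from $A$, so $\xi\in S_A$.

For $t=0$, every $w^0$-good station of $\mathsf W(\sy_0)$ is reached at time $0$, which is enough. Assume the claim for $t$. Let $\mathsf R$ be the set of $w^t$-good stations of $\mathsf W(\sy_t)$ that are reached in period $t$, so that $|\mathsf R|\ge N^2/2-N/4\ge N^2/4$. Let $\mathsf R^+$ consist of $\mathsf R$ and its nearest neighbors in $\mathsf W(\sy_t)$. By Lemma~\ref{lem:schedule}, all stations of $\mathsf R^++(\sy_{t+1}-\sy_t)$ are reached in period $t+1$. They lie in $\mathsf W(\sy_{t+1})$.

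It remains to check that $|\mathsf R^+|\ge N^2/2$, and we may assume $|\mathsf R|<N^2/2$. If $\mathsf R$ contains no full row of the window, then each of the at least $N/4$ rows meeting $\mathsf R$ contains a point of $\mathsf R^+\setminus\mathsf R$. If $\mathsf R$ contains a full row, the same is true of each of the at least $N/2$ columns not contained in $\mathsf R$. In both cases $|\mathsf R^+|\ge|\mathsf R|+N/4\ge N^2/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:quad}}\label{sec:conclusion}

Call $\sz$ \emph{safe} if, for every $w\in\Xi_{3N}$, at most $N/4$ stations of $\sz+[0,3N)\times[-N,2N)$ are $w$-bad. Split the stations into $25$ classes according to their coordinates modulo $5$. For a fixed $w$, the stations of one class are $w$-bad independently. If $\sz$ is not safe, then for some $w$, some class has more than $N/100$ stations that are $w$-bad in this region. Hence
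\[
\PP(\sz\text{ is not safe})\le2^{3N}\cdot25\cdot(9N^2\ve_L)^{N/100}.
\]
This tends to $0$ as $L\to\infty$, because $N^2\ve_L\to0$.

Consider the oriented square lattice with sites $(2Ni,Nk)$, where $i\ge0$ and $i+k$ is even, and with edges $(2N,\pm N)$. Its safe sites form a finitely dependent field, whose range in this lattice does not depend on $L$. By \cite{LSS}, we can fix $L$ so that this field dominates a Bernoulli field of density as close to $1$ as we wish. The contour estimate for oriented percolation \cite[Section~10]{Durrett} then applies: given $n$ consecutive sites of the first column, one of them starts an infinite oriented path of safe sites with probability at least $1-Ce^{-cn}$.

Subdivide each edge of such a path into $N$ increments $(2,\pm1)$. The resulting sequence $(\sy_t)$ satisfies the hypothesis of Lemma~\ref{lem:window}. For $m$ large, the ball $B_m(o)$ contains the sets $A$ associated with at least $cm$ consecutive sites of the first column. The proposition follows. \qed

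\section{Proof of supercritical sharpness}\label{sec:sharp}

We prove Proposition~\ref{prop:sharp} following \cite{DERST}. Lemma~\ref{lem:touch} corresponds to their Proposition~2.1, and they attribute the final sprinkling argument to \cite{Hutchcroft}.

Let $\ve:=(p-q)/3$ and $p':=q+2\ve$. Choose $\beta\in(0,\frac14)$ and then an integer $M$ such that
\[
(1-\ve)^{1/\Delta}<1-4\beta,\qquad(1-\ve)^M\le\beta,
\]
and put $\delta:=\beta^2(1-q)^M$. Given $r$, put $b:=(\Delta+1)^{r+1}$ and $\lambda:=(\ve/b)^b$, and choose an integer $J$ with $(1-\lambda)^J\le\beta$. Let $H$ and $T$ satisfy \eqref{eq:hyp}.

\begin{lemma}\label{lem:touch}
Let $t\ge1$ be an integer, and let $W$ be disjoint from $T$, with $\kappa(W,T)\ge(J+1)t$. With $\PP_{p'}$-probability at least $(1-4\beta)^t$, at least $t$ vertices of $Z:=\partial W$ are joined to $T$ by open paths avoiding $W$.
\end{lemma}

\begin{proof}
We work in $H':=H\setminus W$, and let $Y_x$ be the ball of radius $r+1$ around $x$ in $H'$. Take three independent site percolations on $H'$: a configuration $\omega$ of density $q$, a configuration $\zeta$ of density $\ve$, and \emph{marks} of density $\lambda$. Declare a vertex open if it is open in $\omega$ or $\zeta$, or if it lies in $Y_x$ for some marked $x$.

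This configuration is dominated by $\PP_{p'}$. Indeed, take independent Bernoulli variables $\eta_{x,y}$ of mean $\ve/b$, for $y\in Y_x$. Since $|Y_x|\le b$, we can arrange that $x$ is marked only if all the $\eta_{x,y}$ equal $1$. Each $y$ lies in at most $b$ of the sets $Y_x$, so the union of the marked balls is dominated by a percolation of density $\ve$.

\emph{Midpoints.} Fix a set $K\supseteq T$ in $H'$, and let $K^+:=K\cup\partial K$, the boundary being taken in $H'$. For a set $Y$, let $\Gamma(Y)$ be the set of vertices reachable from $Y$ by a path whose vertices outside $Y$ are $\omega$-open and not in $K^+$. Consider the events
\begin{align*}
\mathcal A(Y)&:=\{\Gamma(Y)\text{ meets }K^+\text{, or has at least $M$ neighbors in }\partial K\},\\
\mathcal B(Y)&:=\{\Gamma(Y)\text{ meets }Z\setminus K\}.
\end{align*}
Both are increasing in $Y$ and in $\omega$, and depend only on $\omega$ outside $K^+$.

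We claim that if $Y$ is a ball of radius $r$ in $H'$, then one of the two events has probability at least $1-\beta$. This is clear if $Y$ meets $K^+\cup Z$. Otherwise $Y$ is also a ball of $H$. If neither event occurs, then the boundary of $\Gamma(Y)$ in $H$ consists of $\omega$-closed vertices and of fewer than $M$ vertices of $\partial K$. Closing the latter separates $Y$ from $T$. By the Harris inequality and \eqref{eq:hyp},
\[
\PP(\mathcal A(Y)^c)\,\PP(\mathcal B(Y)^c)\le\PP\big(\mathcal A(Y)^c\cap\mathcal B(Y)^c\big)\le\delta(1-q)^{-M}=\beta^2,
\]
which proves the claim.

Call $x$ a \emph{midpoint} for $K$ if both $\mathcal A(Y_x)$ and $\mathcal B(Y_x)$ have probability at least $1-\beta$. Consider a path in $H'$ from $Z\setminus K$ to $T$. The event $\mathcal B$ is certain for the $r$-ball around its first vertex, and $\mathcal A$ is certain for the $r$-ball around its last one. So there are consecutive vertices $x,x'$ on it such that $\mathcal B$ has probability at least $1-\beta$ for the $r$-ball around $x$, and $\mathcal A$ for the $r$-ball around $x'$. Both balls lie in $Y_x$, so $x$ is a midpoint. By Menger's theorem, $H'$ contains $(J+1)t$ disjoint paths from $Z$ to $T$. Hence there are at least $Jt$ midpoints whenever $|Z\cap K|<t$.

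\emph{The exploration.} Start with $K=T$, and repeat the following round while $|Z\cap K|<t$. Choose $J$ midpoints for $K$ whose marks have not been inspected, and inspect them. If one of them, say $x$, is marked, reveal $\Gamma(Y_x)$. The round \emph{succeeds} if such an $x$ is found and $\mathcal A(Y_x)\cap\mathcal B(Y_x)$ occurs. In that case we replace $K$ by $K\cup\Gamma(Y_x)$, and otherwise we stop.

Each success increases $|Z\cap K|$. So there are at most $t$ rounds, and enough uninspected midpoints are always available. At the start of a round, $\omega$ has been revealed only in $K^+$, so the round succeeds with conditional probability at least $1-3\beta$. Thus we end with $|Z\cap K|\ge t$ with probability at least $(1-3\beta)^t$.

\emph{Gluing.} Condition on $\omega$ and on the marks, and suppose that all rounds succeeded. Each set $\Gamma(Y_x)$ is connected and open. Either it meets or is adjacent to the set $K$ of its round, or it has at least $M$ neighbors in $\partial K$. In the latter case, one of these neighbors is $\zeta$-open with probability at least $1-\beta$. These events are increasing in $\zeta$, so by the Harris inequality they all occur with probability at least $(1-\beta)^t$. Then every vertex of the final set $K$ is joined to $T$ by an open path in $H'$. Since $(1-3\beta)(1-\beta)\ge1-4\beta$, the lemma follows.
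\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $t:=\lfloor n/(J+1)\rfloor$, which we may assume to be positive. Couple $\omega'\le\omega$, of densities $p'$ and $p$, independently over the vertices. Let $\cI$ be the set of vertices joined to $T$ in $\omega'$. With $\hC_A$ defined from $\omega$, put
\[
\mathcal E:=\big\{A\nconn T\text{ in }\omega,\ |\hC_A\cap\partial\cI|\ge t/\Delta\big\}.
\]

Condition on $\omega'$, and explore $\hC_A$ one vertex at a time. Each inspected vertex of $\partial\cI$ is closed in $\omega'$. It is therefore open in $\omega$ with conditional probability at least $\ve$, and in that case $A\conn T$. Hence $\PP(\mathcal E)\le(1-\ve)^{t/\Delta}$.

Now condition instead on $\{A\nconn T,\ \hC_A=W\}$, where $\kappa(W,T)\ge n$. Then $W$ is disjoint from $\cI\supseteq T$, and $\omega'$ outside $W$ still has law $\PP_{p'}$. By Lemma~\ref{lem:touch}, with conditional probability at least $(1-4\beta)^t$, the set $\partial W$ contains $t$ vertices of $\cI$. Their neighbors in $W$ belong to $\partial\cI$, so $\mathcal E$ occurs. Comparing the two bounds,
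\[
\PP_p\big(A\nconn T,\ \kappa(\hC_A,T)\ge n\big)\le\bigg(\frac{(1-\ve)^{1/\Delta}}{1-4\beta}\bigg)^t\le Ce^{-cn}.\qedhere
\]
\end{proof}

\section{Percolation in rectangles}\label{sec:rect}

We now prove Proposition~\ref{prop:rect}. The graph is $V=\ZZ^2\times F$, and it need not be planar or have any reflection symmetry. We first establish a sprinkled form of local uniqueness. The idea of merging large clusters along their interfaces comes from \cite{BT}, and results of this type for bond percolation on transitive graphs of polynomial growth are proved in \cite{CMT}.

Fix $p_c<p_1<p_2<p$, and couple $\omega_1\le\omega_2$, of densities $p_1$ and $p_2$. Let $\cI$ be the union of the infinite clusters of $\omega_1$, and let $\Lambda_n(z):=z+[-n,n]^2$. By Corollary~\ref{cor:sharp} and \eqref{eq:I2},
\begin{equation}\label{eq:tails}
\PP_{p_1}(\Lambda_n(z)\nconn\infty)\le Ce^{-cn},\qquad\PP_{p_1}\big(v\le|\hC_x|<\infty\big)\le Ce^{-c\sqrt v}.
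\end{equation}
Let $\mathcal U_n(z)$ be the event that $\cI$ meets $\Lambda_n(z)$, and that any two vertices of $\cI\cap\Lambda_{2n}(z)$ are joined by an $\omega_2$-open path in $\Lambda_{4n}(z)$.

\begin{lemma}\label{lem:unique}
There is $\gamma>0$ such that $\PP(\mathcal U_n(z))\ge1-e^{-n^\gamma}$ for all large $n$ and all $z$.
\end{lemma}

\begin{proof}
Take $z=0$ and write $\Lambda_n:=\Lambda_n(0)$. The first requirement is handled by \eqref{eq:tails}. Call a cluster of the restriction of $\omega_1$ to $\Lambda_{4n}$ a \emph{giant} if it meets $\cI\cap\Lambda_{3n}$.

\emph{Step 1: there are boundedly many giants.} Let $t:=\lfloor n/\rho\rfloor$ and $x\in\Lambda_{3n}$. Let $X_j$ be the layers of the breadth-first exploration of $\cC_x$ in $\omega_1$, and $v_j:=|X_0|+\cdots+|X_j|$. Closing $X_j$ stops the exploration. So by \eqref{eq:tails}, for a small enough constant $\eta>0$,
\[
\PP\big(v_j=v,\ |X_j|\le\eta\sqrt v\big)\le(1-p_1)^{-\eta\sqrt v}\,Ce^{-c\sqrt v}\le Ce^{-c\sqrt v/2}.
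\]
If $x\in\cI$, then $v_j\ge j$. Summing over $x$, $j$ and $v$, we find that outside an event of probability $Cn^3e^{-c\sqrt n}$, every $x\in\cI\cap\Lambda_{3n}$ satisfies $|X_j|>\eta\sqrt{v_j}$ for all $j\in[t/2,t]$. Then $\sqrt{v_j}-\sqrt{v_{j-1}}\ge\eta/2$ for these $j$, so $v_t\ge cn^2$. The first $t+1$ layers lie in $\Lambda_{4n}$, and each of their vertices belongs or is adjacent to the giant of $x$. So every giant has at least $cn^2$ vertices, and there are at most $K$ giants, for a constant $K$.

\emph{Step 2: many circuits stay close to the giants.} Let $k:=\lceil n^\alpha\rceil$, with $\alpha\in(0,\frac14)$ to be chosen, and let $r:=\lceil C_0\log k\rceil$. Tile $\ZZ^2$ by squares of side $k$. Call a tile \emph{dense} if, for each of its points $y$, the square $\Lambda_r(y)$ meets an $\omega_1$-cluster with at least $k$ vertices. By \eqref{eq:tails}, we can choose $C_0$, independently of $\alpha$, so that a tile is dense with probability at least $1-C/k$.

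The dense tiles form a finitely dependent field, with range bounded uniformly in $n$. By Peierls' argument, outside an event of probability $Cn^2e^{-k}$, no $*$-connected chain of $k$ distinct non-dense tiles starts in $\Lambda_{3n}$. Inside $\Lambda_{3n}\setminus\Lambda_{2n}$, place at least $cn/k^2$ concentric annuli, each $k$ tiles thick, separated from each other and from the boundary by at least one tile. By planar duality, each annulus contains a nearest-neighbor circuit of $\ZZ^2$ that surrounds $\Lambda_{2n}$ and stays in dense tiles. For large $n$, the $r$-neighborhoods of these circuits are disjoint and lie in $\Lambda_{3n}$.

By \eqref{eq:tails}, outside an event of probability $Cn^2e^{-c\sqrt k}$, every $\omega_1$-cluster that meets $\Lambda_{3n}$ and has at least $k$ vertices is infinite. Then $\Lambda_r(y)$ meets a giant for every point $y$ of every circuit.

\emph{Step 3: sprinkling.} Condition on $\omega_1$ satisfying the conclusions of Steps 1 and 2. Split the giants into two families, each of which meets $\cI\cap\Lambda_{2n}$. Each family contains a path from $\Lambda_{2n}$ to the complement of $\Lambda_{3n}$, so it comes within distance $\rho\le r$ of every circuit. Going around a circuit, we find equal or adjacent points $y,y'$ such that $\Lambda_r(y)$ meets the first family and $\Lambda_r(y')$ meets the second.

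Thus the two families are joined by a path of at most $Cr$ vertices in the $r$-neighborhood of this circuit. The path is $\omega_2$-open with conditional probability at least $(p_2-p_1)^{Cr}\ge k^{-C_1}$, where $C_1>0$ does not depend on $\alpha$. These events are independent for different circuits. So, outside an event of conditional probability $2^K\exp(-cnk^{-2-C_1})$, every such splitting is bridged by an $\omega_2$-open path. In that case, all giants meeting $\cI\cap\Lambda_{2n}$ lie in one $\omega_2$-cluster of $\Lambda_{4n}$.

Taking $\alpha:=1/(4+2C_1)$ and $\gamma:=\alpha/3$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rect}]
Let $H$ be the graph induced on $D\cup Q$, and take $T=Q$. For $x\in D$, the event $x\conn T$ says that $\cC_x^D$ is adjacent to $Q$. We first check \eqref{eq:hyp} with $q=p_2$ and with $r$ independent of $L$. It is trivial for $x\in Q$.

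Let $x\in D$ lie in the cell $z$, and let $e\in\{\pm1\}^2$ point away from the nearest corner of $D$. Let $n_0\ge5$ be a large constant and $n_1:=\lfloor\ell/10\rfloor$. We form a chain of pairs $(n,y)$. It begins with the pairs $(n,z+4ne)$ for $n=n_0,\ldots,n_1$. We then keep $n=n_1$ and move $y$ by unit steps, first vertically and then horizontally, to the center of $Q$. This takes at most $2L^5$ steps.

Each square $\Lambda_{4n}(y)$ of the chain lies in $D\cup Q$, and the last one lies in $Q$. If $(n',y')$ follows $(n,y)$, then $\Lambda_{n'}(y')\subseteq\Lambda_{2n}(y)$. So if all the events $\mathcal U_n(y)$ occur, then $\Lambda_{n_0}(z+4n_0e)$ is joined to $Q$ by an $\omega_2$-open path in $H$. By Lemma~\ref{lem:unique}, this fails with probability at most
\[
\sum_{n\ge n_0}e^{-n^\gamma}+2L^5e^{-n_1^\gamma},
\]
which is at most $\delta$ if $n_0$, and then $L$, are large. The square $\Lambda_{n_0}(z+4n_0e)$ lies in the ball of $H$ of radius $r:=Cn_0$ around $x$, so \eqref{eq:hyp} holds.

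By the Harris inequality, $\PP_p(x\conn T)\ge p^{|B_r(x)|}(1-\delta)$, which gives \eqref{eq:rect1}.

For \eqref{eq:rect2}, by Proposition~\ref{prop:sharp} it suffices to show that $\kappa(W,Q)\ge(\ell/|F|)^{1/2}$ in $H$ whenever $W\subseteq D$ and $|W|\ge\ell$. A set with fewer than $(\ell/|F|)^{1/2}$ vertices misses some row or column of $D$ that meets $W$. It also misses some column of $D$, and some row of $D\cup Q$ that enters $Q$. These three lines contain a path from $W$ to $Q$.
\end{proof}

\section{A graph with exceptional words}\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
We may assume $\ve<1$. Let $b\ge2$ be a large integer. A \emph{cable of depth $h$} consists of two $b$-ary trees of depth $h$ with corresponding leaves identified. Its \emph{terminals} are the two roots, which are at distance $2h$.

Take an infinite rooted $b$-ary tree, and list its non-root vertices as $v_1,v_2,\ldots$, with parents before children. Replace the edge between $v_i$ and its parent by a cable of depth $N_{i-1}+1$. Here $N_0:=0$, and $N_i$ is the total number of vertices in the first $i$ cables. The resulting graph has degrees at most $b(b+1)$.

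We first bound $p_c$. Let $p=\ve$, and choose $b$ such that $bp>2$ and such that a Galton--Watson tree with offspring law $\mathrm{Bin}(b,p^2)$ survives with probability at least $\frac12$. Considering only the paths that use the same branch in both halves of a cable, we see that the interior of each cable has an open crossing with probability at least $\frac12$. These events are independent. So, given that the root is open, its cluster contains a branching process of mean at least $bp/2>1$. Hence $p_c\le\ve$.

Now fix any coloring $\omega$, and define a word by
\[
\xi_t:=1-\omega_{v_i}\qquad\text{for }N_{i-1}\le t<N_i.
\]
Consider an infinite self-avoiding path starting in the cable of index $i_0$. It visits some $v_i$ with $i>i_0$, say at time $t$. Since distinct cables meet only at cut vertices, up to time $t$ the path uses only cables of index at most $i$, and it crosses the whole cable of index $i$. Therefore $N_{i-1}\le t<N_i$, and $\xi_t\ne\omega_{v_i}$. So $\xi\notin S_\infty$.
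\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:single} does not extend to all quasi-transitive graphs. Subdivide once every edge of the $6$-regular tree, so that $p_c=5^{-1/2}<\frac12$. Starting from any vertex, build a word by always choosing the letter with fewer continuations. From the second step on, at most one path reading this word arrives at each generation of vertices of degree $6$. Each time, with a fixed positive probability, the five children of its endpoint have the same color. So almost surely the word is not seen from that vertex.

\begin{problem}
Does the conclusion of Theorem~\ref{thm:single} hold on every transitive graph, for all $p\in(p_c,1-p_c)$?
\end{problem}

For quadratic growth, we obtained only the order of the exponent in \eqref{eq:strong1}.

\begin{problem}
On a quasi-transitive graph of quadratic growth, are $\log\PP_p(S_{B_m(o)}\ne\Xi)$ and $\log\PP_{\bar p}(B_m(o)\nconn\infty)$ asymptotically equivalent?
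\end{problem}

Finally, we have not treated the endpoints $p=p_c$ and $p=1-p_c$. Seeing all words there would require an infinite cluster at criticality. This is expected never to occur on quasi-transitive graphs with $p_c<1$, and for site percolation on $\ZZ^3$ it is excluded in the recent preprint \cite{OAI}. Whenever it is excluded, Theorem~\ref{thm:main} says that all words are seen if and only if both constant words are. Part II.b of the conjecture in \cite{HLNS} predicts that almost all words are still seen at the endpoints when $p_c\le\frac12$, and our arguments do not address this.

\end{document}
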